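# The spaces of Stein and Weinstein structures are weakly homotopy equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cieliebak and Eliashberg that, on a compact manifold with boundary, the natural map from Stein structures to Weinstein structures is a weak homotopy equivalence. We also prove a version with no restriction on the critical points. The main step is a parametric h-principle for the integrability of almost complex structures that admit a strictly plurisubharmonic function.

## 1. Introduction

Let $W$ be a compact $2n$-manifold with boundary, with a fixed Riemannian metric. Let $\mathcal F$ be the space of smooth functions having $\partial W$ as their regular maximal level set.

A *Liouville form* is a 1-form $\lambda$ such that $\omega=d\lambda$ is symplectic. Its Liouville field $X$ is defined by $\omega(X,\cdot)=\lambda$. In [CE], a *Weinstein structure* is a pair $(\lambda,\phi)$ such that $\phi\in\mathcal F$ is generalized Morse (its critical points are nondegenerate or of birth–death type) and, for some $\delta>0$,
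$$d\phi(X)\ge\delta\,(|X|^2+|d\phi|^2).\tag{L}$$

For a field $T$ of endomorphisms of $TW$, put
$$L_T\phi(v)=-d(d\phi\circ T)(v,Tv).$$
If $J$ is an almost complex structure, $\phi$ is *$J$-convex* when $L_J\phi$ is positive definite. In [CE], a *Stein structure* is a pair $(J,\phi)$ with $J$ integrable and $\phi\in\mathcal F$ a $J$-convex generalized Morse function. It determines the Weinstein structure $(-d\phi\circ J,\phi)$.

### Previous results

Building on Eliashberg's existence theorem [E], Cieliebak and Eliashberg proved that $\mathfrak{Stein}\to\mathfrak{Weinstein}$ is bijective on $\pi_0$ and surjective on $\pi_1$ [CE, CE2]. They also treated families in which the Morse function stays fixed. They conjectured that the map is a weak homotopy equivalence [CE, Conjecture 1.4].

Cieliebak [C] identified degenerate critical points as an obstacle to treating higher-dimensional families. He restated the conjecture for arbitrary functions, with (L) replaced by
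$$d\phi=g(X,\cdot)\quad\text{for a smooth bilinear form $g$ with $g(v,v)>0$ for all }v\neq0.\tag{G}$$
The conjecture is still recorded as open in [BZ, §2.3].

### New results

**Theorem A.** *With the $C^\infty$ topologies, $\mathfrak{Stein}\to\mathfrak{Weinstein}$ is a weak homotopy equivalence for every $W$.*

This is a case of a more general theorem. For $\mathcal B\subset\mathcal F$, consider the following spaces. In each, $\phi\in\mathcal B$, and all listed data carry the $C^\infty$ topology.

| Space | Elements |
|---|---|
| $\mathcal S$ | $(J,\phi)$ with $J$ integrable and $\phi$ $J$-convex |
| $\mathcal A$ | $(J,\phi)$ with $J$ almost complex and $\phi$ $J$-convex |
| $\mathcal G$ | $(\lambda,\phi,g)$ satisfying (G) |
| $\mathcal W$ | $(\lambda,\phi,\delta)$ satisfying (L) |
| $\mathcal W^0$ | $(\lambda,\phi)$ satisfying (L) for some $\delta>0$ |

There are natural maps $\mathcal S\to\mathcal A\to\mathcal G\to\mathcal W\to\mathcal W^0$. They are given by $\lambda=-d\phi\circ J$, $g=\omega(\cdot,J\cdot)$ and $\delta=\min_{|v|=1}g(v,v)/(1+\|g\|^2)$.

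**Theorem B.** *Let $\mathcal B$ be invariant under $\phi\mapsto h\circ\phi$ for smooth $h$ with $h'>0$. Suppose that $\mathcal B$ is open, or that each of its members has finitely many critical points. Then*
$$\mathcal S\to\mathcal A\to\mathcal G\to\mathcal W$$
*are weak homotopy equivalences. If $\mathcal B$ consists of generalized Morse functions, so is $\mathcal W\to\mathcal W^0$.*

Theorem A is the case where $\mathcal B$ is the set of all generalized Morse functions.

The case $\mathcal B=\mathcal F$ proves the form of the conjecture stated in [C], with the convention that $g$ varies continuously in families. We make no claim about $\mathcal W^0$ in that case. This case also shows that any pair $(\lambda,\phi)$ satisfying (L), with arbitrary critical set, deforms through such pairs to a Stein structure. The function can then be perturbed to be Morse. For Liouville fields, this answers the deformation question raised at the start of [C].

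### Method

The starting point is Oh's idea [Oh] of constructing a function and an almost complex structure together. He treats $-d\phi\circ J=\lambda$ as a pointwise linear equation for a tame $J$, and joins barrier functions by a convex smoothing of corners. We use the first device in §3 and the second in §4.2. No theorem of [Oh] or [CE] is used.

The deformation of a single Weinstein structure to an element of $\mathcal A$ was also studied in unpublished notes of Giroux; see [Gi]. The profile in §4.2 is a version of Eliashberg's shape functions [E, CE]. Logarithmic cutoffs are used as in the local flexibility lemma of Gromov and Bär–Hanke [BH].

## 2. Preliminaries

A *family* is parametrized by $u$ in a closed disc $D$ of any dimension, continuously in the $C^\infty$ topology. We often omit $u$. The letters $c,C$ denote positive constants that are uniform in $u$.

To prove that a map is a weak equivalence, we take a family in the target that is lifted over $\partial D$, and deform it rel $\partial D$ to a lifted family. After a radial reparametrization, we may assume that it is lifted near $\partial D$. For an inclusion, a deformation through maps of pairs suffices.

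For any torsion-free connection,
$$L_T\phi(v)=\nabla^2\phi(Tv,Tv)-\nabla^2\phi(v,T^2v)-d\phi\big((\nabla_vT)Tv-(\nabla_{Tv}T)v\big).\tag1$$
If $J^2=-1$, put $\partial\phi(v)=d\phi(v)-i\,d\phi(Jv)$. Then
$$L_J(h\circ\phi)=h'L_J\phi+h''|\partial\phi|^2.\tag2$$

Call $\phi$ *$J$-lc* if $L_J\phi(v)>0$ for all $v\ne0$ with $\partial\phi(v)=0$. At a critical point this is $J$-convexity. The condition is open in the 1-jet of $J$ and the 2-jet of $\phi$, and is invariant under $\phi\mapsto h\circ\phi$ with $h'>0$. For a compact family on a compact set, it is equivalent to $L_J\phi+C|\partial\phi|^2>0$ for large $C$, that is, to $J$-convexity of $e^{C\phi}$.

An *$(\eta,\rho)$-cutoff* is a smooth function $\theta:[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[\rho,\infty)$, and satisfies
$$|t\theta'|+|t^2\theta''|\le\eta .$$
Such cutoffs exist for all $\eta,\rho>0$: take a slowly varying function of $\log t$.

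Let $T$ be a real endomorphism without real eigenvalues. Let $\mathbf J(T)$ be the complex structure that acts by $\pm i$ on the generalized eigenspaces whose eigenvalues have $\pm\operatorname{Im}>0$. It depends smoothly on $T$, and equals $T$ if $T^2=-1$.

**Lemma 2.1.** *Let $H$ be a symmetric bilinear form, and put $q_T(v)=H(Tv,Tv)-H(v,T^2v)$. If $q_T>0$, then $T$ has no real eigenvalue, and $q_{T_\tau}>0$ for $T_\tau=(1-\tau)T+\tau\mathbf J(T)$ and $0\le\tau\le1$.*

*Proof.* The form $q_T$ vanishes on real eigenvectors, so there are none.

For a bilinear form $B$, set $(\mathcal D_TB)(v,w)=B(Tv,w)-B(v,Tw)$. Then $(\mathcal D_T^2H)(v,v)=-2q_T(v)$. With $R_t=(t-T)^{-1}$, we have
$$\mathbf J(T)=\frac1\pi\lim_{N\to\infty}\int_{-N}^NR_t\,dt,\qquad (\mathcal D_{R_t}B)(v,w)=(\mathcal D_TB)(R_tv,R_tw).$$
Hence $\mathcal D_{\mathbf J(T)}=\Phi\mathcal D_T$, where
$$\Phi B=\frac1\pi\int_{\mathbb R}B(R_t\,\cdot,R_t\,\cdot)\,dt.$$
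The operator $\Phi$ commutes with $\mathcal D_T$ and preserves negative definiteness. Therefore $\mathcal D_{T_\tau}^2H=(1-\tau+\tau\Phi)^2\mathcal D_T^2H$ is negative definite. ∎

## 3. From Weinstein structures to almost complex structures

In this section the functions $\phi_u$ never change. Let $Z\subset D\times W$ be the compact set where $d\phi=0$.

Write $g(v,w)=-\omega(v,T^{-1}w)$. Then (G) becomes
$$\lambda=-d\phi\circ T,\qquad \omega(v,Tv)>0\quad(v\neq0).$$
This identifies $\mathcal G$ with $\{(T,\phi):L_T\phi>0\}$, and $\mathcal A$ with the subspace where $T^2=-1$.

**Proposition 3.1.** *$\mathcal A\to\mathcal G$ is a weak equivalence.*

*Proof.* Take a family $(T,\phi)$ with $T^2=-1$ for $u$ near $\partial D$. For an $(\eta,\rho)$-cutoff $\theta$, put
$$T^s=T+s\,\theta(|d\phi|)\,(\mathbf J(T)-T),\qquad 0\le s\le1.$$
By Lemma 2.1 and compactness, the sum of the Hessian terms in formula (1) for $T^s$ is uniformly positive on a fixed neighbourhood of $Z$. On $\{|d\phi|\le\rho\}$, the remaining term is $O(\rho+\eta)$. So $L_{T^s}\phi>0$ for small $\eta,\rho$. We may thus assume that $T^2=-1$ near $Z\cup(\partial D\times W)$.

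Off $Z$, the bundle $\xi=\ker d\phi\cap\ker\lambda$ is symplectic, because $d\phi(X)>0$. Let $e_1,e_2$ be the frame of $\xi^\omega$ dual to $d\phi,\lambda$. Then $\omega(e_1,e_2)=1/d\phi(X)>0$. Choose a compatible complex structure on $\xi$ and extend it by $J_0e_1=e_2$. This gives an $\omega$-compatible $J_0$ with $-d\phi\circ J_0=\lambda$.

The Cayley transform
$$J\mapsto S=(J+J_0)^{-1}(J-J_0)=-(J-J_0)(J+J_0)^{-1}$$
identifies the $\omega$-tame complex structures with the convex set $\{SJ_0=-J_0S,\ \|S\|<1\}$, where the norm comes from $\omega(\cdot,J_0\cdot)$ [AL, Ch. II]. The equation $-d\phi\circ J=\lambda$ becomes $d\phi\circ S=0$.

Multiply the transform of $T$ by a cutoff that equals $1$ near $Z\cup(\partial D\times W)$ and is supported where $T^2=-1$. We obtain a tame almost complex structure $J$ with $-d\phi\circ J=\lambda$, equal to $T$ near that set. Along the segment from $T$ to $J$, the form $\lambda$ is constant and tameness is preserved. ∎

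**Lemma 3.2.** *Let $(\lambda,\phi)$ be a family satisfying (L) with a fixed $\delta$. There is a constant $M$ such that, for every $\varepsilon>0$, some family $T$ satisfies*
$$|T|\le M,\qquad \omega(v,Tv)\ge|v|^2/M,\qquad\|\lambda+d\phi\circ T\|_{C^1}\le\varepsilon.\tag3$$
*If tame exact solutions of $\lambda=-d\phi\circ T$ are given for $u$ near $\partial D$, they can be kept on $\partial D$.*

*Proof.* By (L), $|X|$ and $|d\phi|$ are uniformly comparable.

At a point of $Z$, let $A=\nabla X$ and let $H$ be the Hessian operator of $\phi$. The second-order part of (L) is
$$\langle Hv,Av\rangle\ge\delta(|Av|^2+|Hv|^2).$$
So $P(Av)=Hv$ defines a linear map on $\operatorname{im}A$ with $|P|\le1/\delta$ and $\langle Pw,w\rangle\ge\delta|w|^2$. Extend $P$ to $(\operatorname{im}A)^\perp$ as a large multiple of the identity, depending only on $\delta$. Then $g=\langle P\cdot,\cdot\rangle$ is uniformly bounded and $g(w,w)\ge\delta|w|^2/2$. The corresponding $T$ satisfies the first two bounds in (3) with a uniform $M$. For any smooth extension of this $T$, we have $\nabla(\lambda+d\phi\circ T)=0$ at the given point.

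Patch these extensions with a fine partition of unity, doubling $M$. This gives $T^{\rm in}$ near $Z$. Put $\beta=\lambda+d\phi\circ T^{\rm in}$. Since $\lambda$ and $d\phi$ vanish on $Z$, derivatives of the partition functions do not contribute to $\nabla\beta$ there. So we can arrange $|\nabla\beta|<\varepsilon/2$ near $Z$. Also $|\beta|\le C|d\phi|$.

Off $Z$, define $P$ in the same way, starting from $PX=\nabla\phi$ on the line $\mathbb RX$. This gives a smooth exact solution $T^{\rm out}$ with the same two bounds.

Let $T=\theta T^{\rm in}+(1-\theta)T^{\rm out}$, where $\theta=\theta(|d\phi|)$ for an $(\eta,\rho)$-cutoff. Then $\lambda+d\phi\circ T=\theta\beta$ has $C^1$ norm at most $\varepsilon/2+C(\eta+\rho)$. Finally, interpolate with the given solutions by a cutoff that depends only on $u$. ∎

We note a consequence of the first two bounds in (3). Define $Y$ by $\omega(Y,\cdot)=-d\phi\circ T$. Then $d\phi(Y)=\omega(T^{-1}Y,Y)$, so
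$$d\phi(Y)\ge c|d\phi|^2,\qquad|Y|\le C|d\phi|,\tag4$$
with constants independent of $\varepsilon$.

**Proposition 3.3.** *$\mathcal G\to\mathcal W$ is a weak equivalence.*

*Proof.* The coordinate $\delta$ can always be decreased. So it suffices to deform the pairs $(\lambda,\phi)$ while keeping (L) with some uniform constant.

Take $T$ from Lemma 3.2 and put $\lambda^s=(1-s)\lambda-s\,d\phi\circ T$. Then $d\lambda^s=\omega+O(\varepsilon)$, so the Liouville field of $\lambda^s$ is
$$(1-s)X+sY+O(\varepsilon|d\phi|).$$
For small $\varepsilon$, it satisfies (L) uniformly by (4), and $d\lambda^1$ tames $T$. The deformation is constant on $\partial D$. ∎

**Proposition 3.4.** *If $\mathcal B$ consists of generalized Morse functions, $\mathcal W\to\mathcal W^0$ is a weak equivalence.*

*Proof.* Take a family in $\mathcal W^0$. Its constant in (L) need not be locally uniform in $u$. We claim that near each $u_0$ there is a family of primitives $\lambda'_u$ of $\omega_u$ such that $(\lambda'_u,\phi_u)$ satisfies (L) uniformly.

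The claim suffices. For fixed $\omega$ and $\phi$, condition (L) is convex in $\lambda$. We can therefore patch the $\lambda'_u$ by a partition of unity in $u$, using $\lambda_u$ itself near $\partial D$, and then deform $\lambda_u$ linearly to the result.

Near each critical point of $\phi_{u_0}$, choose coordinates $(x,y)\in\mathbb R\times\mathbb R^{2n-1}$ in which $\partial_y^2\phi_{u_0}$ is invertible. For $u$ near $u_0$, the set $\{\partial_y\phi_u=0\}$ is a graph $y=\gamma_u(x)$. Replace $y$ by $y-\gamma_u(x)$. Then $|y|\le C|d\phi_u|$ on a fixed box. Fix a cutoff $\chi$ supported in the box and equal to $1$ near its centre.

Apply Lemma 3.2 to the single structure at $u_0$. For $u$ near $u_0$, the form $\beta=\lambda_u+d\phi_u\circ T$ has $C^1$ norm at most $2\varepsilon$. In each box put
$$k_u=\chi\cdot\Big(\int_0^x\beta_{(t,0)}(\partial_x)\,dt+\sum_jy_j\,\beta_{(x,0)}(\partial_{y_j})\Big).$$
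Where $\chi\equiv1$ we have $|\beta-dk_u|\le C\varepsilon|y|$. Elsewhere $|d\phi_u|\ge c$. Hence $|\beta-dk_u|\le C\varepsilon|d\phi_u|$ on all of $W$. By (4), for small $\varepsilon$ the forms
$$\lambda'_u=\lambda_u-dk_u=-d\phi_u\circ T+(\beta-dk_u)$$
prove the claim. ∎

## 4. Two local lemmas

Use coordinates $(x,y)\in\mathbb R^m\times\mathbb R^{2n-m}$, where $0\le m\le n$. Put
$$r=|y|,\qquad\Delta=\{y=0\},\qquad\Delta_R=\Delta\cap\{|x|\le R\}.$$
Write $v_y$ for the $y$-component of a vector $v$. If $\Delta$ is totally real for a family $J$, then near any compact part of $\Delta$,
$$|v_y|^2+|(Jv)_y|^2\ge c|v|^2.\tag5$$
"Integrable on a set" means that the Nijenhuis tensor vanishes on that set.

### 4.1. Integrability near a totally real disc

We use three classical theorems.

* **Range–Siu** [RS]. A smooth function on a smooth totally real submanifold of a complex manifold can be $C^1$-approximated on compact subsets by restrictions of functions holomorphic near the submanifold.
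* **Hörmander** (see [De, Ch. VIII, §6]). Let $(\Omega,\omega)$ be a Stein Kähler manifold with $i\partial\bar\partial\psi+\mathrm{Ric}(\omega)\ge\omega$. Every $\bar\partial$-closed $(0,1)$-form $\alpha\in L^2(e^{-\psi})$ equals $\bar\partial v$ for some $v$ with $\|v\|\le\|\alpha\|$.
* **Michael** [Mi]. A lower semicontinuous map from a compact metric space to the nonempty closed convex subsets of a Banach space has a continuous selection through any prescribed point.

**Lemma 4.1.** *Let $J$ be a family of almost complex structures near $\Delta_5$ for which $\Delta_5$ is totally real. Suppose that $J$ is integrable on a neighbourhood, in $D\times\mathbb R^{2n}$, of a compact set $A\subset D\times\Delta_3$. Then there is a family $J'$ of integrable structures near $\Delta_3$ such that $J'=J$ at points of $\Delta$ and on a neighbourhood of $A$.*

*Proof.* Since $D\times\Delta_5$ is contractible, the vectors $\partial_{x_j}$ extend to a complex frame along it. Let $\Lambda_{u,x}:(\mathbb R^{2n},J_u(x,0))\to\mathbb C^n$ be the corresponding isomorphism, and put
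$$F_u(x,y)=(x,0)+\Lambda_{u,x}(0,y)\in\mathbb C^n.$$
Along $\Delta$, the differential $dF_u=\Lambda_{u,x}$ is complex linear and invertible.

Choose a function $\chi(u,x)$ equal to $1$ near $A$. Take its support $A'\subset D\times\operatorname{int}\Delta_4$ inside the open set on which $J$ is integrable.

*Claim.* For each $\varepsilon>0$, there is a family of $J_u$-holomorphic maps $G_u$, defined near $A'$, with $|G-F|+|dG-dF|<\varepsilon$ on $A'$.

By a partition of unity in $u$, it suffices to work near one parameter $u_0$. Let $K$ be the slice of $A'$ over $u_0$, which we may assume nonempty. Nearby slices lie in any given neighbourhood of $K$.

Near $K$, the set $F_{u_0}^{-1}(\mathbb R^n)$ is a totally real $n$-manifold. Apply Range–Siu on it to get a $J_{u_0}$-holomorphic map $G$ approximating $F_{u_0}$. Both differentials are complex linear on $K$, so the full differentials are close on $K$. It remains to extend $G$ to a continuous family on a fixed neighbourhood of $K$.

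Choose a proper smooth function $e(x)\ge0$ with zero set $K$ and with zero Hessian on $K$. By (1) and (5), $\varrho=r^2+e(x)$ is $J_u$-convex near $K$. Fix a small $t_0>0$ and a compact neighbourhood $U$ of $u_0$ such that, on a fixed neighbourhood of $Q=\{\varrho\le t_0\}$ and for $u\in U$, the map $G$ is defined, $J_u$ is integrable, and $\varrho$ is $J_u$-convex. Let $E_u\subset C^0(Q,\mathbb C^n)$ be the closure of the space of maps that are $J_u$-holomorphic near $Q$.

The assignment $u\mapsto E_u$ is lower semicontinuous. To see this, let $f$ be $J_{u_1}$-holomorphic near the closure of $\Omega=\{\varrho<t_1\}$, with $t_1$ slightly larger than $t_0$. Then $\bar\partial_uf\to0$ in $C^\infty(\overline\Omega)$ as $u\to u_1$. Each $(\Omega,J_u)$ is Stein. Apply Hörmander's theorem with the Kähler form $-d(d\varrho\circ J_u)$ and the weight $N\varrho$; one large $N$ works for all $u\in U$. We get solutions of $\bar\partial_uv_u=\bar\partial_uf$ with $v_u\to0$ in $L^2(\Omega)$. Interior elliptic estimates are uniform in $u$, so $v_u\to0$ uniformly on $Q$. Thus $f-v_u\in E_u$ tends to $f$.

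Michael's theorem now gives a continuous selection $G_u\in E_u$ with $G_{u_0}=G$. By elliptic estimates, it is continuous in $C^\infty_{\rm loc}(\operatorname{int}Q)$. This proves the claim.

Let $F_j$ be the components of $F$, and set
$$\tilde\chi=\chi+\sum_{j\le m}\partial_{x_j}\chi\cdot(F_j-x_j),\qquad F'=F+\tilde\chi\,(G-F).$$
Along $\Delta$, the form $d\tilde\chi=\sum_j\partial_{x_j}\chi\,dF_j$ is complex linear. So $dF'$ is complex linear along $\Delta$, and it is invertible for small $\varepsilon$. Near $A$ we have $F'=G$. Take $J'=(F')^*i$. ∎

### 4.2. Lowering a critical value

**Lemma 4.2.** *Let $(J,\phi)$ be a family on $Q=\{|x|\le2,\ r\le r_1\}$. Let $a(x)\ge0$ be smooth, supported in $\{|x|<1\}$, and constant near $0$. Assume that, for all $s\in[0,1]$:*

1. *$\phi-sa$ is $J$-convex;*
2. *$y\cdot\partial_y\phi>0$ for $y\ne0$, and $0$ is the only critical point of $(\phi-sa)|_\Delta$;*
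3. *$d\phi\circ J$ vanishes on $T\Delta$.*

*Then for every sufficiently small $\sigma>0$ there is a piecewise smooth path $\psi_\ell$, $0\le\ell\le\sigma+a(0)$, of families of $J$-lc functions with $\psi_0=\phi$. Each $\psi_\ell$ equals $\phi$ near $\partial Q$, equals $\phi-\ell$ near the origin, and has no other critical point.*

We will use this only with $a(0)>0$, and we assume so in the proof.

*Proof.* By (1.) and (3.), $\Delta$ is isotropic for a taming form, hence totally real.

**Step 1: a differential inequality.** We show that there are $\eta>0$ and $r_0<r_1$ such that $\phi+F(r)$ is $J$-lc wherever $0<r\le r_0$ and
$$F'\ge0,\qquad F''\ge-\eta\,\big(1+(F')^3/r\big).\tag6$$

Consider a complex line on which $\partial(\phi+F)$ vanishes. Choose a unit vector $v$ in it with $dr(v)=0$. It suffices to test the Levi form on $v$. Let $\pi$ be the orthogonal projection onto the $y$-directions perpendicular to $\partial_r$. Put
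$$P=F'(r),\qquad q=|dr(Jv)|,\qquad\kappa^2=|\pi v|^2+|\pi Jv|^2.$$
Since $\nabla^2r(w,w)=|\pi w|^2/r$, formulas (1) and (2) give
$$L_J(\phi+F)(v)\ge c+P(\kappa^2/r-C)+F''q^2.$$

We have $|v_y|\le\kappa$ and $Pq=|d\phi(Jv)|$. Hypothesis 3 and inequality (5) therefore give, for small $r$,
$$Pq\le C(\kappa+r),\qquad 1\le C(\kappa+q).\tag7$$
The first inequality implies $\kappa^2\ge P^2q^2/(2C^2)-r^2$. Apply this to half of the term $P\kappa^2/r$. For $r\le1$ we get
$$L_J(\phi+F)(v)\ge\Big[c+P\Big(\frac{\kappa^2}{2r}-C-1\Big)\Big]+\Big(F''+\frac{P^3}{4C^2r}\Big)q^2.$$

If $P\le P_0:=c/(2C+2)$, the square bracket is at least $c/2$. If $P>P_0$, then (7) bounds $\kappa$ below by a positive constant for small $r$. The square bracket is then at least $c$ once $r_0$ is small. Since $q$ is bounded, (6) with small $\eta$ makes the whole expression positive.

**Step 2: an infinitely deep profile.** For $0<r_*<r_0/2$ and $r>r_*$, put
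$$t=\log(r/r_*),\qquad p(r)=(\eta t)^{-1/2}+t^{-1}.$$
Then
$$-rp'=\tfrac12\eta^{-1/2}t^{-3/2}+t^{-2}\le\eta p^3.$$
Fix a smooth function $\zeta$ that equals $1$ for $r\le r_0/2$, is positive for $r<r_0$, and vanishes for $r\ge r_0$. Define
$$F(r)=-\int_r^\infty\zeta p.$$
As $r_*\to0$, the function $p$ tends to $0$ in $C^1[r_0/2,r_0]$. So (6) holds for small $r_*$, which we now fix. The function $F$ vanishes for $r\ge r_0$, is negative for $r<r_0$, and tends to $-\infty$ as $r\downarrow r_*$.

**Step 3: smoothing the corner.** Choose a smooth convex function $\mu$ with $\mu(t)=\max(t,0)$ for $|t|\ge1$, such that $\mu''$ is even and nondecreasing on $[-1,0]$. Then $\mu'\le\mu''$ on $[-1,0]$ and $1-\mu'\le\mu''$ on $[0,1]$. Hence $\mu''\ge\mu'(1-\mu')$. Put
$$M(\alpha,\beta)=\beta+\sigma\mu\big((\alpha-\beta)/\sigma\big).$$
Write $\mathcal Lf=L_Jf+C|\partial f|^2$. For functions $f_1,f_2$, formula (2) gives
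$$\mathcal LM(f_1,f_2)=\mu'\mathcal Lf_1+(1-\mu')\mathcal Lf_2+\Big(\frac{\mu''}\sigma-C\mu'(1-\mu')\Big)|\partial f_1-\partial f_2|^2.\tag8$$

Define
$$w_s=M\big(F(r),\,-\sigma-sa(x)\big),$$
extended smoothly by $-\sigma-sa(x)$ for $r\le r_*$. Then $\partial_rw_s\ge0$, $w_s=0$ for $r\ge r_0$, and
$$\phi+w_s=M(\phi+F,\ \phi-\sigma-sa).$$

By Step 1, we can choose $C\ge1$ so that $\mathcal L(\phi+F)>0$ on the compact set $\{F\ge-\max a-2\}$. Let $\sigma\le1/C$. On that set, (8) shows that $\phi+w_s$ is $J$-lc. Off that set, $\phi+w_s$ is the $J$-convex function $\phi-\sigma-sa$.

**Step 4: cutting off in $x$.** For $|x|\ge1$ we have $w_s=w_0$, a function of $r$ alone. It satisfies
$$|w_0|\le\sigma,\qquad0\le w_0'\le F',\qquad w_0''\ge-|F''|.$$
Its derivative is supported in the closure of $\{-2\sigma\le F<0\}$. As $\sigma\to0$, this set shrinks to $\{r=r_0\}$, where $F'=F''=0$. So $w_0\to0$ in $C^1$ and $\nabla^2w_0\ge-o(1)$.

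Fix a cutoff $\chi(x)$ that equals $1$ near $\{|x|\le1\}$ and is supported in $\{|x|<2\}$. By (1), for small $\sigma$ the functions $\phi+t\chi w_0$, $0\le t\le1$, are $J$-convex. Follow this path by $\phi+\chi w_s$, $0\le s\le1$. These functions are $J$-lc: for $|x|\le1$ use Step 3, and for $|x|\ge1$ they equal $\phi+\chi w_0$.

Along both paths the $r$-derivative is positive off $\Delta$. On $\Delta$, the functions are $\phi-t\sigma\chi$ and $\phi-\sigma\chi-sa$. For small $\sigma$, their only critical point is $0$. Near the origin they differ from $\phi$ by the constants $t\sigma$ and $\sigma+sa(0)$, which we take as the parameter $\ell$. ∎

## 5. Integrability for a fixed function

**Theorem 5.1.** *Let $\phi\in\mathcal F$ have finitely many critical points, of arbitrary type. Let $\mathcal J(\phi)$ be the space of almost complex structures for which $\phi$ is $J$-lc. The inclusion of the integrable structures into $\mathcal J(\phi)$ is a weak equivalence.*

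*Proof.* Call a family in $\mathcal J(\phi)$ *admissible* if it is integrable for $u\in\partial D$. We deform a given admissible family, through admissible families, until it is integrable everywhere.

**Crossing regular values.** Suppose that $J$ is integrable on $\{\phi\le b\}$ and that $[b,b']$ contains no critical value. Let $X$ be the Liouville field of the $J$-convex function $e^{C\phi}$. Let $\Theta_s$ be the flow of
$$-\chi(\phi)\,X/d\phi(X),$$
where $\chi\ge0$ equals $1$ on $[b,b']$ and vanishes near the critical values.

We have $\phi\circ\Theta_s=h_s\circ\phi$ with $h_s'>0$, so $\Theta_s^*J$ is admissible. At time $b'-b$ it is integrable on $\{\phi\le b'\}$. This also works for $b'=\max\phi$, when the $\Theta_s$ are embeddings of $W$ into itself.

For a Liouville form $\lambda$ and any function $f$, the Lie derivative of $\lambda$ along $fX$ is $f\lambda$. Consequently,
$$d\phi\circ\Theta_s^*J\ \text{ is a positive multiple of }\ d\phi\circ J.\tag9$$

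Starting from the empty sublevel set, it remains to cross one critical value. Subtracting a constant, assume that this value is $0$. Assume that $J$ is integrable on $\{\phi\le b\}$, where $b<0$ and $[b,0)$ contains no critical value. We may also assume that $J_u$ is integrable for $u$ near $\partial D$.

We work simultaneously in disjoint small neighbourhoods of the critical points $p$ of value $0$.

**Step 1: an isotropic disc through $p$.** Let $H$ be the Hessian of $\phi$ at $p$. The form $g=H+H(J\cdot,J\cdot)$ is a $J$-invariant inner product. Write $H=g(A\cdot,\cdot)$. Then $A+J^{-1}AJ=I$, so $J$ maps the $\nu$-eigenspace of $A$ to the $(1-\nu)$-eigenspace.

Let $E$ be the sum of the eigenspaces with $\nu\le0$, and $N$ the sum of those with $\nu>0$. Then $JE\subset N$, $H(E,N)=0$ and $H|_N>0$. The dimension $m$ of $E$ depends only on $H$, so $E$ and $N$ vary continuously with $u$. Trivialize them over $D$ to get a family of coordinates $(x,y)$ centred at $p$, with $x$ along $E$ and $y$ along $N$.

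The set $\{\partial_y\phi=0\}$ is a graph $y=\gamma(x)$ tangent to $E$. Replace $y$ by $y-\gamma(x)$. Near $p$ we then have
$$\partial_y\phi(x,0)=0,\qquad y\cdot\partial_y\phi\ge cr^2.\tag{10}$$

Along $\Delta$, write $J(e,0)=(P(x)e,R(x)e)$. Here $P(0)=0$, and $R(x)$ is injective for small $x$. Set $B=P(R^{\mathsf T}R)^{-1}R^{\mathsf T}$, so that $BR=P$ and $B(0)=0$. Consider the isotopy
$$\Xi_t(x,y)=\big(x+t\chi(x/\rho,y/\rho)B(x)y,\ y\big),$$
where $\chi$ is a compactly supported cutoff equal to $1$ near $0$.

The map $\Xi_t-\mathrm{id}$ is $O(\rho)$ in $C^1$ and $O(1)$ in $C^2$, and $d\phi=O(\rho)$ on its support. By (1), $\Xi_t^*J$ is admissible for small $\rho$. Along $\Delta$ near $p$, we have $(\Xi_1^*J)(e,0)=(0,Re)$. After replacing $J$ by $\Xi_1^*J$, we therefore have, near $p$,
$$d\phi\circ J|_{T\Delta}=0.\tag{11}$$

Shrink and rescale the chart so that (10) and (11) hold near the box $\{|x|\le5,\ r\le1\}$, and so that $p$ is the only critical point in the box. Put $f=\phi|_\Delta$. By (10), its only critical point is $0$.

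**Step 2: approaching the critical level.** Fix a bump function of $x$ that is supported in $\{|x|<1\}$ and equals $1$ near $0$. Let $a$ be $2\varepsilon$ times this function. Choose $\varepsilon>0$ so small that:

* $f-sa$ has only the critical point $0$, for all $s\in[0,1]$;
* $[-3\varepsilon,\varepsilon]$ contains neither $\max\phi$ nor a nonzero critical value.

Cross regular values to make $J$ integrable on $\{\phi\le-\varepsilon/2\}$. We keep $\phi$ and the charts. By (9), condition (11) survives. In particular $\Delta$ is still totally real, since it is isotropic for the taming form of $e^{C\phi}$.

**Step 3: integrability near the disc.** Apply Lemma 4.1 with
$$A=\{(u,x)\in D\times\Delta_3:\ u\in\partial D\ \text{ or }\ f_u(x)\le-\varepsilon\}$$
to obtain $J'$. Choose a cutoff $\chi(x)$ that equals $1$ near $\{|x|\le2\}$ and is supported in $\{|x|<3\}$. Near $\Delta$, put
$$J^\tau=\mathbf J\big(J+\tau\chi(J'-J)\big),\qquad\phi^\tau=\phi+\tau k(x)r^2,\qquad0\le\tau\le1,$$
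where $k\ge0$ is to be chosen.

Along $\Delta$ we have $J^\tau=J$ and $d\phi^\tau=d\phi$. By (1) and (5), at points of $\Delta$,
$$L_{J^\tau}\phi^\tau(v)\ge L_J\phi(v)+\tau\big(ck-C|d\phi|\big)|v|^2.$$
The constants do not depend on $k$, and the term $C|d\phi|$ is absent for $|x|\ge3$.

Choose $x_0>0$ so small that, on $\Delta_{x_0}$, the function $a$ is constant and $L_J\phi(v)>C|d\phi||v|^2$ for $v\neq0$. Take $k$ supported in $\{0<|x|<4\}$ and very large on $\{x_0\le|x|\le3\}$. Then:

* $\phi^\tau$ is $J^\tau$-lc along $\Delta$ for every $\tau$;
* $\phi^1-sa$ is $J'$-convex along $\Delta_2$ for every $s\in[0,1]$.

Now substitute $\tau=t\theta(r)$, where $\theta$ is an $(\eta,\rho)$-cutoff. This defines pairs $(J_t,\phi_t)$ on $W$ for $0\le t\le1$.

We have $\partial_\tau J^\tau=O(r)$ and $\partial_\tau\phi^\tau=kr^2$. So for $r\le\rho$, the 1-jet of $J_t$ and the 2-jet of $\phi_t$ at $(x,y)$ are within $O(\eta+\rho)$ of those of $(J^\tau,\phi^\tau)$ at $(x,0)$, with $\tau$ frozen at the value $t\theta(r)$. Hence $\phi_t$ is $J_t$-lc for small $\eta,\rho$.

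Moreover, $\phi_t=\phi$ on $\Delta$ and near $p$, and $y\cdot\partial_y\phi_t\ge(c-C\eta)r^2$. So no new critical point appears. For small $\rho$, we have $J_t=J$ on $\{\phi\le-\varepsilon\}$ and for $u\in\partial D$, because $J'=J$ near $A$.

Write $(\tilde J,\tilde\phi)=(J_1,\phi_1)$, and note that $\tilde\phi\ge\phi$. For small $r_1$, the structure $\tilde J$ is integrable on $Q=\{|x|\le2,\ r\le r_1\}$, and $(\tilde J,\tilde\phi,a)$ satisfies the hypotheses of Lemma 4.2 on $Q$.

**Step 4: crossing the critical level.** Apply Lemma 4.2 in all the boxes $Q$ with the same $\sigma<\varepsilon$, and extend the functions $\psi_\ell$ by $\tilde\phi$. Let $\psi$ be the final function. Its critical value at the points $p$ is $-2\varepsilon-\sigma$.

A point of $\{\psi\le-\varepsilon\}$ either lies in a box $Q$ or satisfies $\phi\le\tilde\phi=\psi\le-\varepsilon$. So **$\tilde J$ is integrable on $\{\psi\le-\varepsilon\}$.**

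It remains to restore the function $\phi$. Let $h_\ell$ be the flow of a vector field on $\mathbb R$ that is supported in $(-3\varepsilon,\varepsilon)$ and equals $1$ near $[-2\varepsilon-\sigma,0]$. Concatenate the paths $(J_t,\phi_t)$ and $(\tilde J,h_\ell\circ\psi_\ell)$, and call the result $(\hat J_s,\hat\phi_s)$.

Each $\hat\phi_s$ is $\hat J_s$-lc, has the same critical points as $\phi$, and equals $\phi$ near those points and near $\partial W$. Therefore
$$-(\partial_s\hat\phi_s)\,\nabla\hat\phi_s/|\nabla\hat\phi_s|^2$$
generates an isotopy $\Theta_s$ with $\hat\phi_s\circ\Theta_s=\phi$.

The families $\Theta_s^*\hat J_s$ are admissible. The last one is integrable on $\{\phi\le b'\}$, where $b'=h_{2\varepsilon+\sigma}(-\varepsilon)$ lies in $(0,\varepsilon)$. This completes the induction. ∎

## 6. Proof of Theorem B

A map is a *Serre microfibration* if every homotopy of a disc, with a given initial lift, lifts for some positive time. Weiss [We, Lemma 2.2] proved that a Serre microfibration with weakly contractible fibres is a Serre fibration, and hence a weak equivalence.

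**Lemma 6.1.** *Let $Y_0\subset Y$ be spaces, let $E\subset B\times Y$ be open, and put $E_0=E\cap(B\times Y_0)$. If $E_0\to E$ is a weak equivalence on each fibre over $B$, then it is a weak equivalence.*

*Proof.* Let $\mathcal P$ be the space of pairs $(b,\gamma)$, where $\gamma$ is a path in the fibre $E_b$ that ends in $Y_0$. Shrinking paths to their endpoints deformation retracts $\mathcal P$ onto $E_0$.

Consider the map $\mathcal P\to E$, $(b,\gamma)\mapsto(b,\gamma(0))$. Its fibres are homotopy fibres of the inclusions $(E_0)_b\to E_b$, so they are weakly contractible.

This map is a microfibration. Given a homotopy $(b_{u,t},y_{u,t})$ and initial lifts $\gamma_u$, go back from $y_{u,t}$ to $y_{u,0}$ along the homotopy and then follow $\gamma_u$. By openness and compactness, this path lies in the fibre over $b_{u,t}$ for all $u$ and all small $t$. Weiss's lemma now applies. ∎

By §3, it only remains to prove that $\mathcal S\to\mathcal A$ is a weak equivalence.

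**Functions with finitely many critical points.** Define $\mathcal S'\supset\mathcal S$ and $\mathcal A'\supset\mathcal A$ by replacing "$J$-convex" with "$J$-lc". The deformation
$$\phi\mapsto(e^{t\phi}-1)/t,\qquad t\ge0,$$
starts at $\phi$ and preserves both $\mathcal B$ and $J$-convexity. It eventually makes any compact family of $J$-lc functions $J$-convex. So both inclusions are weak equivalences.

Apply Lemma 6.1 with $B=\mathcal B$ and $E=\mathcal A'$, taking for $Y$ the space of almost complex structures and for $Y_0$ the integrable ones. Its hypothesis is Theorem 5.1. Hence $\mathcal S'\to\mathcal A'$ is a weak equivalence, and so is $\mathcal S\to\mathcal A$.

**Open $\mathcal B$.** By Tougeron's theorem, function germs of infinite Milnor number form a set of infinite codimension [To; Wa]. Thom transversality then shows that every member of a generic smooth finite-dimensional family of functions has only isolated critical points.

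Take a map $(D,\partial D)\to(\mathcal A,\mathcal S)$. Keeping $J_u$ fixed, smooth the functions $\phi_u$ in $u$ by a partition of unity. Then perturb them away from $\partial W$ to a generic family. Since $J$-convexity and membership in $\mathcal B$ are open conditions, linear interpolation to the new functions is a homotopy of maps of pairs.

The new functions lie in the set of members of $\mathcal B$ with finitely many critical points. The previous case, applied to that set, deforms the map into $\mathcal S$.

This proves Theorem B, and with it Theorem A. ∎
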